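\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\O{\Omega}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\p{\partial}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}

\begin{document}

\centerline{\bf CONVEXIFIABILITY OF REAL ALGEBRAIC}
\centerline{\bf HYPERSURFACES IS UNDECIDABLE}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that no algorithm decides whether a bounded strongly pseudoconvex
real-algebraic domain is biholomorphic to a convex domain. The same holds for
local convexifiability at an isolated weakly pseudoconvex point, and for
embeddability into a convex hypersurface in any prescribed codimension. The
proof realizes an arbitrary linear differential equation with polynomial
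coefficients as the obstruction to convexifying a compact hypersurface.
\end{abstract}

\section{Introduction}

We are concerned with the following question:

\smallskip
{\em Can one tell from the equation of a pseudoconvex real-algebraic
hypersurface whether it embeds holomorphically into a convex hypersurface of a
given dimension? In particular, which strongly pseudoconvex domains are
biholomorphic to convex ones?}
\smallskip

An embedding of $M\subset\C^n$ into $M'\subset\C^{n+q}$ is a holomorphic
embedding $F$ of a neighborhood of $M$ with $F(M)\subset M'$. Its codimension is
$q$, and it is transversal if it pulls back a defining function of $M'$ to one of
$M$. A smooth hypersurface is convex if its second fundamental form is
semi-definite.

Our question is the convex case of the embedding problem studied by Huang and
Zaitsev \cite{HZ}. Webster \cite{W2} embedded every Levi-nondegenerate
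real-algebraic hypersurface into a hyperquadric. Spheres do not suffice: there
are strongly pseudoconvex algebraic counterexamples, local ones in \cite{HZ} and
compact ones due to Huang and Xiao \cite{HX}. Convex targets are much more
flexible. A strongly pseudoconvex hypersurface is convex in suitable local
coordinates, and Forn\ae ss \cite{F} embedded every strongly pseudoconvex domain
into a strongly convex one of large dimension. At weakly pseudoconvex points the
local statement fails by Kohn and Nirenberg \cite{KN}, and the global one by
Sibony \cite{Si}. It is shown in \cite{HZ} that no piece of the Kohn-Nirenberg
hypersurface maps nontrivially into a compact, locally convexifiable algebraic
hypersurface. Kol\'a\v r \cite{K1,K2} found explicit necessary conditions and
sufficient conditions for local convexifiability in $\C^2$.

For the global problem in codimension zero, Lempert's theory \cite{L} supplies
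necessary conditions, such as the equality of the Carath\'eodory and Kobayashi
distances. Costara \cite{C} showed that this equality is not sufficient. Pflug
and Zwonek \cite{PZ} found strongly linearly convex domains that are not
biholomorphic to convex ones. The domains biholomorphic to strongly linearly
convex ones have recently been characterized in \cite{X}. To our knowledge, no
comparable criterion is known for convex domains.

We show that there is no effective criterion. Theorem~\ref{global} below gives
a single polynomial family of strongly pseudoconvex domains in which
biholomorphic equivalence to a convex domain is undecidable.
Theorem~\ref{local} does the same for local convexifiability of compact
hypersurfaces that are strongly pseudoconvex away from one point. Neither
theorem assumes any boundary regularity of the map or of the convex domain.
Theorem~\ref{codim} treats embeddings of arbitrary prescribed codimension. We
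also find algebraic domains all of whose convex realizations are non-smooth, and
others all of whose convex realizations are transcendental
(Corollary~\ref{examples}).

These results follow from Theorem~\ref{pde}, which converts a linear
differential equation into a convexification problem. That the solvability of
such equations is undecidable is due to Denef and Lipshitz \cite{DL}, and we use
their device of substituting Euler operators into a Diophantine polynomial. We
also use the idea of averaging analytic discs in a convex image and applying the
maximum principle, which goes back to the rigidity theorems of Suffridge
\cite{Su} and Mok and Tsai \cite{MT}. The new point is the construction of
domains for which this averaging produces a prescribed differential equation,
and for which that equation is the only obstruction to convexity.

Our dimensions are large, and we do not settle the case of unrestricted
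codimension. These questions are stated in the last section.

\section{Hypersurfaces whose embeddability into convex ones cannot be decided}

By an {\em algebraic family} in $\C^n$ we mean a polynomial $\rho$ with rational
coefficients in a parameter $t$ and the real coordinates of $\C^n$, with the
following property. For each $t\in[0,1]$, the set $\O_t=\{\rho(t,\cdot)<0\}$ is
a bounded domain, and the differential of $\rho(t,\cdot)$ does not vanish on
$M_t=\{\rho(t,\cdot)=0\}$. We write $p_*=(1,0,\dots,0)$.

Fix a recursively enumerable set $\mathcal S$ of positive integers. In the next
three theorems, $\ell$ denotes a positive integer.

\subsection{Strongly pseudoconvex hypersurfaces}

\begin{Thm}\label{global}
For every sufficiently large $n$ there is an algebraic family of strongly
pseudoconvex domains $\O_t\subset\C^n$ for which the following are equivalent:
\begin{enumerate}
\item $\ell\notin\mathcal S$;
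\item $\O_{1/\ell}$ is biholomorphic to a convex domain;
\item a biholomorphic map defined near $\overline{\O}_{1/\ell}$ sends
$\O_{1/\ell}$ onto a convex domain.
\end{enumerate}
\end{Thm}

Taking for $\mathcal S$ the halting set, we see that no algorithm decides (2) or
(3), even when the dimension and the degree of $\rho$ are fixed. In particular,
convexifiability is not a semialgebraic condition on the coefficients of $\rho$.
Nor can one compute the least codimension in which a compact strongly
pseudoconvex algebraic hypersurface embeds into the boundary of a bounded convex
domain.

\subsection{Hypersurfaces with one weakly pseudoconvex point}

\begin{Thm}\label{local}
For every sufficiently large $n$ there is an algebraic family of pseudoconvex
domains $\O_t\subset\C^n$, strongly pseudoconvex except at $p_*\in M_t$, for
which the following are equivalent:
\begin{enumerate}
\item $\ell\notin\mathcal S$;
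\item $\O_{1/\ell}\cap U$ is biholomorphic to a convex domain for some open
neighborhood $U$ of $p_*$;
\item a biholomorphic map defined near $\overline{\O}_{1/\ell}$ sends
$\O_{1/\ell}$ onto a convex domain.
\end{enumerate}
\end{Thm}

The usual notion of local convexifiability at $p_*$, by a holomorphic change of
coordinates, lies between (2) and (3). Hence it is undecidable too.

\subsection{Embeddings of prescribed codimension}

\begin{Thm}\label{codim}
Let $q\ge0$. For every sufficiently large $n$ there is an algebraic family of
pseudoconvex domains in $\C^n$, with $p_*\in M_t$, for which the following are
equivalent:
\begin{enumerate}
\item $\ell\notin\mathcal S$;
\item a neighborhood of $p_*$ in $M_{1/\ell}$ embeds transversally into a
$C^\infty$ convex hypersurface in $\C^{n+q}$;
\item $M_{1/\ell}$ embeds transversally into a compact convex real-analytic
hypersurface in $\C^{n+q}$.
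\end{enumerate}
\end{Thm}

\subsection{Differential equations as obstructions}

Consider a linear equation for a holomorphic function $f(x)$,
\begin{equation}\label{E}
\sum_{|\mu|\le r}a_\mu(t,x)\,\p^\mu f=a_*(t,x),
\end{equation}
where $a_\mu,a_*$ are polynomials with rational coefficients and $t\in[0,1]$ is
a parameter. Fix $\Lambda>0$. Call a solution {\em admissible} if it is
holomorphic in the unit ball and its derivatives of order at most $r+3$ have sup
norm less than $\Lambda$ there. Call it {\em regular} if it is admissible and
extends holomorphically past the closed ball.

\begin{Thm}\label{pde}
Given \eqref{E}, $\Lambda$ and $q\ge0$, for every sufficiently large $n$ there
are three algebraic families in $\C^n$ with the following respective properties,
for all $t\in[0,1]$.
\begin{enumerate}
\item[(a)] $\O_t$ is strongly pseudoconvex. If it is biholomorphic to a convex
domain, then \eqref{E} has a solution in the unit ball.
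\item[(b)] $\O_t$ is pseudoconvex, and $p_*$ is its only weakly pseudoconvex
boundary point. If $\O_t\cap U$ is biholomorphic to a convex domain for some open
neighborhood $U$ of $p_*$, then \eqref{E} has a solution near $0$.
\item[(c)] $\O_t$ is pseudoconvex and $p_*\in M_t$. If a neighborhood of $p_*$
in $M_t$ embeds transversally into a $C^\infty$ convex hypersurface in
$\C^{n+q}$, then \eqref{E} has a solution near $0$.
\end{enumerate}
Conversely, in (a) and (b) an admissible solution yields a biholomorphic map of
$\O_t$ onto a bounded convex domain. If the solution is regular, this map is
biholomorphic near $\overline\O_t$. In (c) a regular solution yields a
transversal embedding of $M_t$ into a compact convex real-analytic hypersurface
in $\C^{n+q}$.
\end{Thm}

\begin{proof}[Proof of Theorems \ref{global}--\ref{codim}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{M}, there is an
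integer polynomial $P$ such that $\ell\in\mathcal S$ if and only if
$P(\ell,\mu)=0$ for some tuple $\mu$ of nonnegative integers. Let $e$ be the
degree of $P$ in $\ell$, and take for \eqref{E} the equation
$$
\prod_i(2-x_i)\cdot t^eP\Big(\frac1t,\ x_1\frac{\p}{\p x_1},\
x_2\frac{\p}{\p x_2},\dots\Big)f=t^e .
$$
For $t=1/\ell$, a series $f=\sum f_\mu x^\mu$ solves it exactly when
$$
P(\ell,\mu)f_\mu=\prod_i2^{-\mu_i-1}\quad\text{for all }\mu .
$$
If $\ell\in\mathcal S$, there is no solution near $0$. If $\ell\notin\mathcal S$,
then $|P(\ell,\mu)|\ge1$ for all $\mu$, so there is a solution with
$|f_\mu|\le2^{-|\mu|}$. It is regular, for a constant $\Lambda$ independent of
$\ell$. Now apply Theorem~\ref{pde}.
\end{proof}

The next three sections prove Theorem~\ref{pde}.

\section{Domains attached to a differential equation}

We use coordinates $z=(z_0,z_1,\dots,z_k)$, $k\ge2$, where $x=(z_2,\dots,z_k)$
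are the variables of \eqref{E}. We write $\p_i=\p/\p z_i$ and suppress the
parameter $t$. The first step is to put \eqref{E} into the form that convexity
will produce.

\begin{Lem}\label{pfaff}
For every sufficiently large $m$ there is a finite set $\mathcal V$ of vectors
$v=(v^2,\dots,v^m)$ of polynomials in $(t,z)$ with rational coefficients, each
having an entry equal to $1$, such that the system
\begin{equation}\label{S}
d\theta_2=dz_0,\qquad \sum_{\alpha=2}^m v^\alpha\,d\theta_\alpha=0
\quad(v\in\mathcal V)
\end{equation}
has the following properties.
\begin{enumerate}
\item A solution $f$ of \eqref{E} gives a solution of \eqref{S} whose entries
are fixed polynomials in $t$, $z$ and the derivatives of $f$ of order at most
$r+1$.
\item There is an index $\alpha_0\ge2$ such that, for every holomorphic solution
of \eqref{S} and every fixed $z_0$, the function
$x\mapsto\p_0\theta_{\alpha_0}(z_0,0,x)$ solves \eqref{E}.
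\end{enumerate}
\end{Lem}

\begin{proof}
Consider first a relation
\begin{equation}\label{elem}
\sum_\alpha c_\alpha(x)\,\p_i\theta_\alpha=0
\end{equation}
with polynomial coefficients and a single index $i\ne1$. Introduce new unknowns
$\lambda$ and $\lambda_h$, $h\notin\{1,i\}$, and the equation
\begin{equation}\label{enc}
d\lambda+\sum_{h\ne1,i}z_h\,d\lambda_h+z_1\sum_\alpha c_\alpha\,d\theta_\alpha=0,
\end{equation}
which has the required form. Apply $d$ to \eqref{enc} and take the coefficient
of $dz_1\wedge dz_i$. This gives \eqref{elem} on $\{z_1=0\}$. Conversely, if the
$\theta_\alpha$ are independent of $z_1$ and satisfy \eqref{elem}, then
\eqref{enc} holds with $\lambda_h=z_1\sum c_\alpha\p_h\theta_\alpha$ and
$\lambda=-\sum z_h\lambda_h$.

Now take as unknowns $\theta_2$, functions $F_\mu$ for $|\mu|\le r$, and
functions $G_{\mu i}$ for $|\mu|<r$ and $i\ge2$. Let $1_i$ be the unit
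multi-index. Impose $d\theta_2=dz_0$, and encode by \eqref{enc} each of the
relations
\begin{gather*}
\p_0G_{\mu i}-\p_0F_\mu+z_i\p_0F_{\mu+1_i}=0,\qquad
\p_iG_{\mu i}+z_i\p_iF_{\mu+1_i}=0,\\
\sum_\mu a_\mu\p_0F_\mu-a_*\p_0\theta_2=0 .
\end{gather*}
If $f$ solves \eqref{E}, these hold for $\theta_2=z_0$, $F_\mu=z_0\p^\mu f$ and
$G_{\mu i}=F_\mu-z_iF_{\mu+1_i}$. This proves (1). For (2), apply $\p_i$ to the
first relation and $\p_0$ to the second, and subtract. We get
$\p_0F_{\mu+1_i}=\p_i\p_0F_\mu$ on $\{z_1=0\}$, so the third relation says that
$\p_0F_0$ solves \eqref{E} there. Finally, $m$ can be increased by adding
unknowns that occur in no equation.
\end{proof}

Let $e_0,\dots,e_m$ be the standard basis of $\C^{m+1}$, and let $b\cdot v$
denote the bilinear product. Regard $v\in\mathcal V$ as a vector with
$v^0=v^1=0$. For a small rational $\eps>0$, list the following pairs as
$(b_j,v_j)$, $1\le j\le J$:
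\begin{enumerate}
\item[(I)] $(0,e_\alpha)$ for $0\le\alpha\le m$, each repeated $q+2$ times;
\item[(II)] $(e_\alpha,e_\beta)$ for $\alpha\ge1$ and $\beta\ne\alpha$; the pair
$(e_0,e_1)$; and $(e_\alpha-e_1,e_\alpha+e_1)$ for $\alpha\ne1$;
\item[(III)] $(e_0,v)$ for $v\in\mathcal V$; and
$(e_0+\eps z_0e_2,\ e_2-\eps z_0e_0)$.
\end{enumerate}
In every case $b_j\cdot v_j=0$, and some entry $v_j^{\alpha(j)}$ is identically
$1$.

\begin{Lem}\label{flat}
Let $B$ be an $(m+1)\times(m+1)$ matrix of holomorphic $1$-forms on a convex
domain $G\subset\C^{k+1}$. Suppose that $dB+B\wedge B=0$ and
\begin{equation}\label{B}
b_j\cdot(dv_j+Bv_j)=0,\qquad 1\le j\le J.
\end{equation}
Then \eqref{S} has a solution on $G$ with $\eps\,d\theta_\alpha=B_{0\alpha}$.
Conversely, if $\theta_2,\dots,\theta_m$ solve \eqref{S} and
$\theta=(0,0,\theta_2,\dots,\theta_m)$, then $B=\eps\,e_0\,d\theta^T$ satisfies
\eqref{B}.
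\end{Lem}

\begin{proof}
For the pairs (II), condition \eqref{B} says exactly that
$B=\tau I+e_0\vartheta^T$, where $\tau$ is a scalar form and
$\vartheta_0=\vartheta_1=0$. For such $B$, the pairs (III) give exactly
$\vartheta\cdot v=0$ for $v\in\mathcal V$, and $\vartheta_2=\eps\,dz_0$. Also
$B\wedge B=0$, so flatness gives $d\vartheta=0$. Thus $\vartheta=\eps\,d\theta$
on $G$, and both assertions follow.
\end{proof}

We now define the domains. There are two parameters:
$$
(\kappa,\iota)=\big((J+1)^{-2},1\big),\quad(0,1),\quad(0,0)
$$
in cases (a), (b), (c) respectively. For $u\in\C^{m+1}$ put
$T_ju=u-u_{\alpha(j)}v_j(z)$, so that $T_jv_j=0$ and
$b_j\cdot u=b_j\cdot T_ju$. Set
\begin{gather*}
\sigma=|1-z_0|^2+\kappa,\qquad \delta_j=|z_1|^2-j\sigma,\qquad
\chi_j=\prod_{i\ne j}\delta_i,\qquad g_j=|z_1|^2\chi_j^2,\\
Q(z,u)=\sum_j\chi_j^2\Big(|T_ju|^2+
\iota\,\big(\Im(\bar z_1^2u_{\alpha(j)})\big)^2\Big).
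\end{gather*}
Until Lemma~\ref{key}, the letter $C$ and the symbol $O$ refer to constants
independent of $\eps\in(0,1]$ and $t\in[0,1]$. They may depend on $\Lambda$. We
shall decrease $\eps$ finitely many times in terms of these constants. Choose an
integer $K\ge\max(2,q)$ with $\sum\chi_j^2|b_j|^2\le C(1+|z|^2)^K$, and define
\begin{equation}\label{rho}
\begin{split}
\rho(z,u)={}&|z|^2-1+\eps(|z|^2-1)^{2K}\\
&+2\eps\,\Re\sum_jg_j\,b_j\cdot u+Q(z,u)+\eps^{-1}|u|^4 .
\end{split}
\end{equation}
Let $\O=\{\rho<0\}$. This is the required family in cases (a) and (b). In case
(c) further variables will be added in \S\ref{poscodim}. The pair $(b_j,v_j)$
will impose its condition along
$$
Z_j=\{z:\ |z|=1,\ \delta_j(z)=0\},
$$
where all $\chi_i$ with $i\ne j$ vanish. For $|z|\le2$ we have
$|dg_j|\le C|\chi_j|$, and hence
\begin{equation}\label{dg}
(|g_j|+|dg_j|)\,|T_ju|\le C\sqrt{Q(z,u)} .
\end{equation}

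\begin{Lem}\label{domain}
For small $\eps$, \eqref{rho} defines an algebraic family. Moreover, $\rho>0$ for
$|z|\ge2$, and
\begin{equation}\label{lower}
\rho\ge|z_0|^2+\tfrac12|z_1|^2+|x|^2+\eps^{-1}|u|^4-1\qquad\text{for }|z|\le2 .
\end{equation}
\end{Lem}

\begin{proof}
Completing squares gives
$$
2\eps\,\Re\sum g_j\,b_j\cdot T_ju+Q\ge-\eps^2|z_1|^4\sum\chi_j^2|b_j|^2
\ge-C\eps^2|z_1|^4(1+|z|^2)^K .
$$
The last quantity is absorbed by $\eps(|z|^2-1)^{2K}$ when $|z|\ge2$, and by
$\frac12|z_1|^2$ when $|z|\le2$. This proves both inequalities. In particular
$|u|^4\le\eps$ on $\{\rho\le0\}$.

If $\frac12\le|z|\le2$ and $|u|^4\le\eps$, the radial derivative of $\rho$ in $z$
is at least $1-C\eps^{1/4}>0$. If $|z|\le\frac12$, the function
$s\mapsto\rho(z,su)$ is convex and is negative at $s=0$. Therefore $d\rho\ne0$ on
$\{\rho=0\}$. The same two facts connect each point of $\O$, inside $\O$, to
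$\{|z|\le\frac12,\ u=0\}$.
\end{proof}

We write $D^2$ for the second derivative along the real line with direction
$(\xi,\eta)$, and $\p_\xi$ for the real directional derivative in $z$.

\begin{Lem}\label{hess}
Let $\theta=(0,\theta_1,\dots,\theta_m)$ be holomorphic on an open set
$R\subset\{|z|<2\}$, with derivatives of order at most $2$ bounded by $C$. Put
$$
N=I+\eps e_0\theta^T,\qquad \wt b_j=(N^{-1})^Tb_j,\qquad
\wt\rho(z,\wt u)=\rho(z,N^{-1}\wt u).
$$
For small $\eps$, on $R\times\{|\wt u|^4<2\eps\}$ we have
\begin{equation}\label{H}
D^2\wt\rho\ge|\xi|^2+Q(z,N^{-1}\eta)+\eps^{-1}|\wt u|^2|\eta|^2
+4\eps\,\Re\sum_jg_j\,\p_\xi\wt b_j\cdot\eta .
\end{equation}
\end{Lem}

\begin{proof}
Note that $N^{-1}=I-\eps e_0\theta^T$. Write $Q(z,N^{-1}\wt u)=|L(z)\wt u|^2$,
where $L(z)$ is real-linear and bounded in $C^2$. Put
$E=|\wt u|(|\xi||\eta|+|\xi|^2)$. We estimate the terms of $\wt\rho$ in turn.

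The terms depending only on $z$ contribute at least $(2-C\eps)|\xi|^2$. The term
$|L\wt u|^2$ contributes at least $2|L\eta|^2-CE$. The term linear in $\wt u$
contributes
$$
4\eps\,\Re\sum g_j\,\p_\xi\wt b_j\cdot\eta
+4\eps\,\Re\sum(\p_\xi g_j)\,b_j\cdot T_jN^{-1}\eta+O(\eps|\xi|^2),
$$
and the middle expression is $O(\eps|\xi||L\eta|)$ by \eqref{dg}. Finally, let
$u=N^{-1}\wt u$ along the line. Then $|u|=(1+O(\eps))|\wt u|$ and
$$
\dot u=\eta+O\big(\eps(|\eta|+|\wt u||\xi|)\big),\qquad
\ddot u=O\big(\eps(|\xi||\eta|+|\wt u||\xi|^2)\big).
$$
Since $D^2|u|^4\ge4|u|^2|\dot u|^2-4|u|^3|\ddot u|$, the quartic term contributes
at least $3\eps^{-1}|\wt u|^2|\eta|^2-CE$. To conclude, use
$$
CE\le2\eps^{-1}|\wt u|^2|\eta|^2+O(\eps^{1/4})|\xi|^2,\qquad
C\eps|\xi||L\eta|\le|L\eta|^2+O(\eps^2)|\xi|^2 .
$$
\end{proof}

\begin{Cor}\label{psc}
The function $\rho$ is plurisubharmonic near $\overline\O$. The domain $\O$ is
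strongly pseudoconvex in case (a), and $p_*$ is its only weakly pseudoconvex
boundary point in case (b).
\end{Cor}

\begin{proof}
Take $\theta=0$ and add the inequalities \eqref{H} for $(\xi,\eta)$ and
$(i\xi,i\eta)$. The last terms cancel because $b_j$ is holomorphic. So four times
the Levi form of $\rho$ is at least
\begin{equation}\label{levi}
2|\xi|^2+Q(z,\eta)+Q(z,i\eta)+2\eps^{-1}|u|^2|\eta|^2 .
\end{equation}
Let $\iota=1$, and suppose that \eqref{levi} vanishes at a boundary point for a
nonzero vector. Then $\xi=0$, $u=0$ and $|z|=1$. Assume $\sigma>0$, so that at
most one $\delta_j$ vanishes. If $z_1\ne0$, choose $j$ with $\chi_j\ne0$. We get
$\eta_{\alpha(j)}=0$ and $T_j\eta=0$, so $\eta=0$. If $z_1=0$, no $\chi_j$
vanishes, so $\eta$ is a multiple of both $e_0$ and $e_1$, and again $\eta=0$.
Hence $\sigma=0$, which forces $\kappa=0$ and $z=p_*$. At that point $Q$ and all
$g_j$ vanish, so the Levi form is indeed degenerate.
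\end{proof}

\begin{Cor}\label{suff}
An admissible solution of \eqref{E} gives a biholomorphic map
$\Phi(z,u)=(z,N(z)u)$ of $\O$ onto a bounded convex domain. If the solution is
regular, $\Phi$ is biholomorphic near $\overline\O$.
\end{Cor}

\begin{proof}
Lemma~\ref{pfaff} gives a solution $\theta$ of \eqref{S} on the convex set
$R=\{|z|<2,\ |x|<1\}$, bounded in $C^2$ in terms of $\Lambda$. Put
$\theta_0=\theta_1=0$. By Lemma~\ref{flat}, $B=N^{-1}dN=\eps e_0\,d\theta^T$
satisfies \eqref{B}. Differentiating $\wt b_j\cdot Nv_j=0$, we obtain
$$
d\wt b_j\cdot Nv_j=-b_j\cdot(dv_j+Bv_j)=0 .
$$
Hence $\p_\xi\wt b_j\cdot\eta=\p_\xi\wt b_j\cdot NT_jN^{-1}\eta$. By \eqref{dg},
the last term of \eqref{H} is therefore
$O\big(\eps|\xi|\,Q(z,N^{-1}\eta)^{1/2}\big)$, and so
\begin{equation}\label{conv}
D^2\wt\rho\ge\tfrac12|\xi|^2 .
\end{equation}
By \eqref{lower}, $\Phi(\O)$ is the set where $\wt\rho<0$ in
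$R\times\{|\wt u|^4<2\eps\}$. It is thus bounded and convex. For a regular
solution, the same argument applies with $|x|<1$ replaced by a slightly larger
ball.
\end{proof}

\section{Rigidity of convex realizations}

We show that every convex realization of $\O$ produces a matrix $B$ as in
Lemma~\ref{flat}. The first lemma provides supporting functions along $Z_j$,
whether or not \eqref{E} is solvable.

\begin{Lem}\label{support}
For small $\eps$, all $p\in Z_j$ and all $(z,u)\in\O$,
$$
\Re\big(\bar p\cdot z-1+\eps g_j(p)\,b_j(z)\cdot u\big)<0 .
$$
\end{Lem}

\begin{proof}
We have $g_i(p)=0$ for $i\ne j$. So $\rho(z,u)$ minus twice the left side is at
least
$$
|z-p|^2+Q(z,u)+2\eps\,\Re\sum_i\big(g_i(z)-g_i(p)\big)\,b_i(z)\cdot T_iu .
$$
By Taylor's formula at $z$ and \eqref{dg}, the sum is
$O(|z-p|\sqrt Q+|z-p|^2)$. The whole expression is thus nonnegative for small
$\eps$.
\end{proof}

For $-1\le c<1$ put
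$$
G_c=\{|z|<1,\ \Re z_0>c\},\qquad
Z_j^c=\{p\in Z_j:\ \Re p_0>c,\ p_1\cdots p_k\ne0\}.
$$
The caps $G_c$ are convex and shrink to $p_*$ as $c\to1$. On $Z_j^c$ we have
$\sigma>0$ and $\delta_i=(j-i)\sigma$, so $g_j\ne0$ there. By the {\em slice of
$p$} we mean the set $\{z\in G_c:\ z_0=p_0,\ z_1\cdots z_k\ne0\}$.

Let $U$ be an open set containing $\overline G_c\times\{0\}$. Suppose that $\Phi$
maps $\O\cap U$ biholomorphically onto a convex domain. Let $\omega$ be the
restriction of $(\Phi')^{-1}d\Phi'$ to $G_c\times\{0\}$. This is a matrix of
holomorphic $1$-forms on $G_c$, and $d\omega+\omega\wedge\omega=0$. Split its
$u$-columns into the block $A$ formed by the $z$-rows and the block $B$ formed by
the $u$-rows.

\begin{Lem}\label{key}
For $p\in Z_j^c$, the following $1$-form vanishes at every point of the slice of
$p$:
\begin{equation}\label{id}
\bar p_0(Av_j)_0+\sum_{i=1}^k\frac{|p_i|^2}{z_i}(Av_j)_i
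+\eps g_j(p)\,b_j\cdot(dv_j+Bv_j).
\end{equation}
\end{Lem}

\begin{proof}
In this proof constants may depend on all the data. Write
$\zeta*z=(z_0,\zeta z_1,\dots,\zeta z_k)$ and $V(z)=z_1^2v_j(z)$. Let $\xi$ be a
real tangent vector to the unit sphere at $p$, and let $p(s)$ be the geodesic of
the sphere with $p(0)=p$ and $\dot p(0)=\xi$. For small real $s$ consider the
discs
$$
\varphi_s(\zeta)=\big(\zeta*p(s),\ sV(\zeta*p(s))\big),\qquad|\zeta|\le1 .
$$
They lie in $U$. On them, the terms with index $j$ in \eqref{rho} and in $Q$
vanish identically, because $u$ is a multiple of $v_j$ and
$\bar z_1^2u_{\alpha(j)}$ is real. The terms with other indices contain the
factor $\delta_j^2$, and $\delta_j=O(|s|+1-|\zeta|)$. Hence, for some $\gamma>0$
and all small $s$,
\begin{align*}
\rho(\varphi_s(\zeta))&\le-2\gamma(1-|\zeta|)+C|s|(|s|+1-|\zeta|)^2\\
&\le-\gamma(1-|\zeta|)+2C|s|^3 .
\end{align*}
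So there are radii $r_s=1-O(|s|^3)$ such that
$\varphi_{\pm s}(r_s\zeta)\in\O\cap U$ for $|\zeta|<1$. By convexity,
$$
\psi_s(\zeta)=\Phi^{-1}\Big(\tfrac12\Phi\big(\varphi_s(r_s\zeta)\big)
+\tfrac12\Phi\big(\varphi_{-s}(r_s\zeta)\big)\Big)
$$
is a holomorphic disc in $\O$. Put $\Gamma=(\Phi')^{-1}\Phi''$, and let dots
denote $s$-derivatives at $0$. Locally uniformly in $|\zeta|<1$,
\begin{equation}\label{mid}
\psi_s=\varphi_0+\frac{s^2}2
\big(\ddot\varphi+\Gamma(\dot\varphi,\dot\varphi)\big)+O(|s|^3).
\end{equation}

Write $\psi_s(\zeta)=(z(\zeta),u(\zeta))$, and set
$$
h_s(\zeta)=\bar p_0z_0(\zeta)+\frac1\zeta\sum_{i\ge1}\bar p_iz_i(\zeta)-1
+\eps g_j(p)\,b_j(z(\zeta))\cdot u(\zeta).
$$
Since $\O$ is bounded, Lemma~\ref{support} at the points $(\zeta/|\zeta|)*p$ gives
$\limsup\Re h_s\le0$ as $|\zeta|\to1$. For a function $h$ with at most a simple
pole at $0$, with residue $a$, put $h^\sharp=h-a/\zeta+\bar a\zeta$. This
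real-linear operation removes the pole and does not change the real part on the
unit circle. By the maximum principle, $\Re h_s^\sharp\le0$ in the disc.

Put $X=\zeta*\xi$ and
$$
\nu=\big(\bar p_0,\ \bar p_1/\zeta,\dots,\bar p_k/\zeta,\
\eps g_j(p)b_j(\zeta*p)\big).
$$
We regard $X$ as a vector in the $z$-directions, and $V$ and $\p_XV$, evaluated
at $\zeta*p$, as vectors in the $u$-directions. Then $\dot\varphi=X+V$ and
$\ddot\varphi=-|\xi|^2\,\zeta*p+2\p_XV$. By \eqref{mid},
$2s^{-2}h_s\to H_0+H_1+H_2$, locally uniformly after multiplication by $\zeta$.
Here
$$
H_0=\nu\cdot\Gamma(V,V),\qquad H_1=2\,\nu\cdot\big(\Gamma(X,V)+\p_XV\big),
$$
and $H_2$ is a real-homogeneous quadratic expression in $\xi$. Both $V$ and
$\p_XV$ are divisible by $\zeta^2$. Hence $H_0$ and $H_1$ are holomorphic and
vanish at $\zeta=0$. Replacing $\xi$ by $\tau\xi$, we obtain
$$
\Re\big(H_0+\tau H_1+\tau^2H_2^\sharp\big)\le0
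\qquad(\tau\in\mathbb R,\ |\zeta|<1).
$$
Taking $\tau=0$ gives $H_0\equiv0$ by the maximum principle. Dividing by $\tau$
and letting $\tau\to0$ from both sides gives $\Re H_1\equiv0$, and so
$H_1\equiv0$.

Since $H_1$ is complex-linear in $\xi$, it vanishes for all $\xi\in\C^{k+1}$.
Also $\Gamma(X,V)=\omega(X)V$, and $b_j\cdot v_j=0$ gives
$b_j\cdot\p_XV=z_1^2\,b_j\cdot\p_Xv_j$. Thus \eqref{id} vanishes at
$z=\frac12*p$. Now \eqref{id} depends on $p$ only through
$p_0,|p_1|,\dots,|p_k|$. Rotating $p_1,\dots,p_k$, we see that it vanishes on a
totally real $k$-torus in the slice. By holomorphy it vanishes on the whole
slice.
\end{proof}

Put $W_c=\{z_0:\ \Re z_0>c,\ 1-|z_0|^2>J\sigma\}$. If $\kappa=0$, this open set
contains all real $z_0<1$ close to $1$. If $\kappa=(J+1)^{-2}$ and $c=-1$, it
contains $J/(J+1)$. The functions $C_h$ in the next lemma are needed only in
\S\ref{poscodim}.

\begin{Lem}\label{sep}
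Assume $W_c\ne\emptyset$. Let $A_0,\dots,A_k,C_1,\dots,C_q$ be holomorphic
functions on $G_c$. Suppose that for $q+2$ values of $j$ and all $p\in Z_j^c$,
$$
\bar p_0A_0+\sum_{i=1}^k\frac{|p_i|^2}{z_i}A_i
+\sum_{h=1}^q\Big(\frac{|p_1|^2}{z_1}\Big)^{h+1}C_h=0
$$
on the slice of $p$. Then all $A_i$ and $C_h$ vanish.
\end{Lem}

\begin{proof}
Fix $z\in G_c$ with $z_0\in W_c$ and $z_1\cdots z_k\ne0$, and take $p_0=z_0$.
Then $|p_1|^2=j\sigma>0$, while $|p_2|^2,\dots,|p_k|^2$ are arbitrary positive
numbers with sum $1-|z_0|^2-j\sigma$. Hence the quotients $A_i/z_i$, $i\ge2$,
have a common value $\lambda$, and
$$
\bar z_0A_0+(1-|z_0|^2)\lambda+j\sigma\Big(\frac{A_1}{z_1}-\lambda\Big)
+\sum_{h=1}^q\Big(\frac{j\sigma}{z_1}\Big)^{h+1}C_h=0 .
$$
This is a polynomial in $j$ of degree at most $q+1$ with $q+2$ roots. So $C_h=0$,
$A_1=z_1\lambda$ and $\bar z_0(A_0-z_0\lambda)+\lambda=0$. These identities hold
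on an open set. Applying $\p/\p\bar z_0$ to the last one gives $A_0=z_0\lambda$,
and then $\lambda=0$. The identity theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pde} (a), (b)]
By Lemma~\ref{domain} and Corollaries~\ref{psc} and~\ref{suff}, it remains to
derive a solution from a convex realization $\Phi$. In case (a) take $U=\C^n$ and
$c=-1$. In case (b) take $c$ so close to $1$ that
$\overline G_c\times\{0\}\subset U$. In both cases $W_c\ne\emptyset$.

Apply Lemma~\ref{key} to the pairs (I). By Lemma~\ref{sep}, used for each
coefficient of these $1$-forms, $Ae_\alpha=0$ for all $\alpha$. Thus $A=0$, and
$d\omega+\omega\wedge\omega=0$ gives $dB+B\wedge B=0$. Since $g_j(p)\ne0$,
Lemma~\ref{key} now gives \eqref{B} on an open subset of $G_c$, hence on $G_c$.
By Lemmas~\ref{flat} and~\ref{pfaff}, for real $z_0\in(c,1)$ the function
\begin{equation}\label{f}
f(x)=\eps^{-1}B_{0\alpha_0}(\p_0)\big|_{(z_0,0,x)}
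\end{equation}
solves \eqref{E} on $\{|x|^2<1-z_0^2\}$. In case (a) we take $z_0=0$. All
sufficiently large $n$ occur, since $m$ can be increased.
\end{proof}

Formula \eqref{f} also transfers properties of $\Phi$ to the solution.

\begin{Cor}\label{examples}
There are bounded strongly pseudoconvex real-algebraic domains $\O'$ and $\O''$
with the following properties.
\begin{enumerate}
\item $\O'$ is biholomorphic to a bounded convex domain, but to none with
$C^\infty$ boundary.
\item $\O''$ is biholomorphic to a bounded convex domain with real-analytic
boundary, but to none with smooth real-algebraic boundary.
\end{enumerate}
\end{Cor}

\begin{proof}
We use Theorem~\ref{pde}(a) with one variable $x$. By Bell's theorem \cite{B}, a
biholomorphic map from a smoothly bounded strongly pseudoconvex domain onto a
smoothly bounded pseudoconvex domain extends to a diffeomorphism of the closures.

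For (1) take the equation $(1-x)(xf)'+\frac92xf=\frac92$. Its only solution near
$0$ is $f=(1-(1-x)^{9/2})/x$, which is admissible for large $\Lambda$. A smoothly
bounded convex realization would make $\omega$ smooth up to the boundary. By
\eqref{f}, $f$ would then be smooth at $x=1$, which it is not.

For (2) take $(2-x)f'=1$. This equation has a regular solution and no algebraic
one. A map onto a convex domain with smooth algebraic boundary would extend
holomorphically, by Bell's theorem and the Lewy-Pinchuk reflection principle. By
Webster's theorem \cite{W1} on local equivalences of Levi-nondegenerate algebraic
hypersurfaces, it would be algebraic. Then \eqref{f} would be an algebraic
solution.
\end{proof}

\section{Embeddings of positive codimension}\label{poscodim}

In positive codimension the midpoints used above need not lie in the image of the
map. We replace them by Levi-null directions, and we add variables that use up
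the $q$ extra dimensions of the target.

\begin{proof}[Proof of Theorem \ref{pde} (c)]
Let $\kappa=\iota=0$. For $y,w\in\C^q$ put
\begin{gather*}
Y(z,y)=\sum_{h=1}^q\Big(\tfrac12|y_h|^2+2\eps\,\Re(\bar z_1^{h+1}y_h)\Big),\\
\rho_q(z,u,w)=\rho(z,u)+Y(z,w_1^2,\dots,w_q^2)+\tfrac12\sum_h|w_h|^4,
\end{gather*}
and let $M=\{\rho_q=0\}\subset\C^n$. We have
$$
Y\ge\tfrac14|y|^2-C\eps^2|z_1|^4(1+|z|^2)^K,
$$
and $D^2Y\ge-C\eps|\xi|^2$ for $|z|\le2$, $|y|\le3$. The first inequality shows
that the bounds of Lemma~\ref{domain} hold for $\rho+Y$, with $\frac14|y|^2$
added to the right side of \eqref{lower}. The rest of that proof applies to
$\rho_q$, using the convex function $s\mapsto\rho_q(z,su,\sqrt s\,w)$. So
$\rho_q$ defines an algebraic family. By the second inequality and \eqref{levi},
$\rho+Y$ is plurisubharmonic in the relevant region. Hence $M$ is pseudoconvex.

Suppose that \eqref{E} has a regular solution. By \eqref{conv}, the function
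$$
\rho'(z,\wt u,w,y)=\wt\rho(z,\wt u)+Y(z,y)+\tfrac12\sum|w_h|^4
$$
is convex on the convex region $|z|<2$, $|x|<1+\delta$, $|\wt u|^4<2\eps$,
$|y|<3$, for some $\delta>0$. It is negative at $0$, and $\{\rho'\le0\}$ is
compact in this region. So $\{\rho'=0\}$ is a compact convex real-analytic
hypersurface. The embedding $F=(z,Nu,w,w_1^2,\dots,w_q^2)$ satisfies
$\rho'\circ F=\rho_q$, as required.

Conversely, let $F$ embed a neighborhood of $p_*$ in $M$ transversally into a
smooth convex hypersurface $M'=\{\rho'=0\}\subset\C^{n+q}$. Write
$\rho'\circ F=a\rho_q$ with $a\ne0$, and put $\nu'=(\p\rho'\circ F)/a$. Then
\begin{equation}\label{conormal}
\nu'F'=\p\rho_q\quad\text{on }M .
\end{equation}
Let $V$ be a complex tangent vector to $M$ on which the Levi form vanishes. The
Levi form of $M'$ then vanishes on $F'V$. By convexity, both $F'V$ and $iF'V$ lie
in the kernel of the second fundamental form of $M'$. Therefore
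\begin{equation}\label{null}
d\nu'\cdot F'V=0\quad\text{on the real tangent space of }M .
\end{equation}
Along the sphere $S=\{|z|=1,\ u=0,\ w=0\}$, this applies to $V=\p/\p w_h$ at
every point. Since $\iota=0$, it also applies to $V=v_j$ at the points of $Z_j$.

Let $H(z)$ be the holomorphic square matrix of size $n+q$ with columns
$$
F_{z_i},\qquad F_{u_\alpha},\qquad F_{w_h},\qquad F_{w_hw_h},
$$
evaluated at $(z,0,0)$. We label these four blocks by $z,u,w,y$. Differentiate
the $w_h$-component of \eqref{conormal} in the direction $\Re w_h$, and use
\eqref{null}. This gives $\nu'\cdot F_{w_hw_h}=2\eps\bar z_1^{h+1}$ on $S$. Hence
\begin{equation}\label{nu}
\nu:=\nu'H=\Big(\bar z,\ \ \eps\sum_jg_jb_j,\ \ 0,\ \
2\eps(\bar z_1^2,\dots,\bar z_1^{q+1})\Big)\quad\text{on }S .
\end{equation}

We claim that $H(p_*)$ is invertible. Suppose that $H(p_*)\beta=0$. Then
$\nu\cdot\beta=\nu'(H-H(p_*))\beta$ belongs to the ideal of smooth germs on $S$
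generated by $z_0-1,z_1,\dots,z_k$. The functions $g_j$ belong to this ideal too.
The CR vector fields
$$
\bar L_i=\frac\p{\p\bar z_i}-\frac{z_i}{z_0}\frac\p{\p\bar z_0},\qquad1\le i\le k,
$$
preserve it. Evaluating $\nu\cdot\beta$, $\bar L_i(\nu\cdot\beta)$ and
$\bar L_1^{h+1}(\nu\cdot\beta)$ at $p_*$ shows that the $z$- and $y$-components
of $\beta$ vanish. The other components vanish because $F$ is an immersion. This
proves the claim.

Thus $\omega=H^{-1}dH$ is holomorphic near $\overline G_c$ for some $c$ close to
$1$. On $S$ we have $d\nu=d\nu'\,H+\nu\omega$. So \eqref{null} gives
$\nu\omega V=d\nu\cdot V$ for the vectors $V$ listed above. For $i\ne j$, both
$g_i$ and $dg_i$ vanish on $Z_j$. Using \eqref{nu} and $b_j\cdot v_j=0$, we get
\begin{equation}\label{id2}
\nu\omega v_j+\eps g_j\,b_j\cdot dv_j=0,\qquad
\nu\omega\,\frac{\p}{\p w_h}=0\qquad\text{at the points of }Z_j^c .
\end{equation}
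These identities hold at first on the real tangent space of $S$, and then on all
vectors by complex linearity.

Fix $p\in Z_j^c$. On the torus $z_0=p_0$, $|z_i|=|p_i|$, we have $g_j=g_j(p)$
and $\bar z_i=|p_i|^2/z_i$ for $i\ge1$. After these substitutions, \eqref{id2}
extends holomorphically to the slice of $p$. For the pairs (I), the
$u$-component of $\nu$ vanishes on $Z_j$. Lemma~\ref{sep} therefore shows that
the blocks $\omega_{zu},\omega_{yu},\omega_{zw},\omega_{yw}$ vanish, where the
first index refers to rows. For the remaining pairs, \eqref{id2} now says that
$B=\omega_{uu}$ satisfies \eqref{B}, and that $b_j\cdot\omega_{uw}=0$. The $b_j$
span $\C^{m+1}$, so $\omega_{uw}=0$.

Since $\omega_{zu}$, $\omega_{yu}$ and $\omega_{uw}$ vanish, the $uu$-block of
$d\omega+\omega\wedge\omega=0$ is $dB+B\wedge B=0$. Lemmas~\ref{flat}
and~\ref{pfaff} give a solution of \eqref{E} near $0$.
\end{proof}

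\section{Open problems}

The hypersurfaces of Theorem~\ref{codim} depend on $q$, so the following remains
open.

\medskip
{\bf Question 1:} {\em Is it decidable whether a compact pseudoconvex
real-algebraic hypersurface embeds transversally into a convex hypersurface of
some dimension? Is the Kohn-Nirenberg property of \cite{HZ} decidable?}
\medskip

Our construction uses directions along which convexity degenerates, and it needs
many variables.

\medskip
{\bf Question 2:} {\em Is it decidable whether a strongly pseudoconvex
real-algebraic domain is biholomorphic to a strongly convex one? Is
convexifiability of such domains decidable in $\C^2$?}

\end{document}
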